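\documentclass[10pt,a4paper,reqno,oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}

\title[Stable blow up for the Dirac equation]
{Stable blow up for the nonlinear Dirac equation with potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the three dimensional Soler equation, with a polynomial self-interaction of sufficiently high degree, an arbitrary mass and an arbitrary smooth potential. We prove that there is an open set of initial data for which the solution blows up in finite time. No symmetry is assumed, and the charge can be arbitrarily small. The singularity forms along a light ray, much faster than the self-similar rate, and has a universal profile of Thomas--Fermi type.
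\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the singularities of the Soler equation on $\R^{1+3}$ with a potential,
\begin{equation}\label{eq:main}
 i\psi_t=\mathcal D\psi+V(x)\psi+f(\overline\psi\psi)\beta\psi,
 \qquad \psi(0,x)=\psi_0(x),
\end{equation}
where $\psi$ takes values in $\C^4$ and
\[
 \mathcal D=i^{-1}(\alpha_1\partial_1+\alpha_2\partial_2+\alpha_3\partial_3),
 \qquad \overline\psi\psi=\psi^*\beta\psi .
\]
The $4\times4$ matrices $\alpha_1,\alpha_2,\alpha_3,\beta$ are hermitian, anticommute, and have square $I$. The self-interaction is a real polynomial
\[
 f(S)=gS^k+\text{lower order terms},\qquad g\ne0,
\]
whose constant term is the mass. The matrix $V(x)$ is hermitian and smooth, and is bounded together with all its derivatives. Problem \eqref{eq:main} is locally well posed in $H^m$ for $m\ge2$, and the charge $\|\psi(t)\|_{L^2}^2$ is conserved.

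The model goes back to \cite{Soler}, and its small solutions are well understood (see e.g.\ \cite{EV}, \cite{MNNO}, and for solitary waves \cite{BC}). For the cubic equation, global existence with a small potential and small $H^1$ data with angular regularity was proved in \cite{CD}. For $V=0$ the critical space $H^1$ was reached in \cite{BH}, \cite{BoC}. Several classes of large data are also known to give global solutions, see \cite{CH}, \cite{DLZ}, \cite{CHN}.

Much less is known about the breakdown of large solutions, because the usual mechanisms are not available. Solutions independent of $x$ (for $V=0$) have constant modulus, and the energy density has no sign, so that the virial identity gives no contradiction. Blow up was proved in \cite{DO} for a nonlinearity which does not conserve the charge, while in one dimension classical self-similar blow up was excluded for a class of conservative models in \cite{HP}. Very recently Dong and Zhao \cite{DZ} constructed smooth data which blow up for the cubic Soler equation. These data are built from an infinite cascade of tuned pulses, and the theorem gives neither stability nor a profile. This leaves open whether singularities are exceptional, that is, whether \emph{generic} smooth data give global solutions. We show that they do not when the degree of $f$ is large.

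\begin{theorem}\label{the:open}
Let $k>100$. There is an integer $m=m(k)$ with the following property. For every $\epsilon>0$ there exist $\psi_0^\circ\in C_c^\infty(\{|x|<\epsilon\})$ with $\|\psi_0^\circ\|_{L^2}<\epsilon$, and $\epsilon'>0$, such that for all $\psi_0\in H^m(\R^3)$ with
\begin{equation}\label{eq:data}
 \|\psi_0-\psi_0^\circ\|_{H^m(\{|x|<\epsilon\})}<\epsilon'
\end{equation}
the solution of \eqref{eq:main} blows up before time $\epsilon$.
\end{theorem}

\begin{corollary}\label{cor:dense}
Let $k>100$. The data which blow up in finite time contain an open subset of $H^m$ which is dense in $L^2$. In particular, blow up has positive probability for every Borel probability measure on $H^m$ with full support.
\end{corollary}

We can also describe the singularity. We use the null coordinates
\[
 \xi=\frac{x_3-t}2,\qquad \eta=-\frac{x_3+t}2,\qquad y=(x_1,x_2),
\]
and the exponents $b,a,\mu>0$ defined by
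\begin{equation}\label{eq:exps}
 b=\frac4{k-1},\qquad a=1+b,\qquad (\mu+a)(\mu+a+1)=ka(a+1).
\end{equation}
The profile is a positive solution $s(\xi,\eta)$ of the Thomas--Fermi type equation
\begin{equation}\label{eq:TF}
 s_{\eta\eta}=\eta^{k+1}s^k,\qquad s(\tau^\mu\xi,\tau\eta)=\tau^{-a}s(\xi,\eta),
\end{equation}
which is smooth for $\xi,\eta\ge0$ away from the origin (Lemma \ref{lem:profile}).

\begin{theorem}\label{the:profile}
For each $\psi_0$ as in Theorem \ref{the:open} there is a point $(T,X)$, $0<T<\epsilon$, such that \eqref{eq:main} has a classical solution in the cone $\{|x-X|\le T-t,\ 0\le t<T\}$. After a Poincar\'e transformation which moves $(T,X)$ to the origin, this solution satisfies near the vertex
\begin{equation}\label{eq:asym}
 \overline\psi\psi=\kappa\,\eta\, s(\xi,\eta)+O(\rho^{\delta-b}),\qquad
 |\psi|\simeq\rho^{-3-b},\qquad \rho=\eta+\xi^{1/\mu},
\end{equation}
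with $\kappa>0$ depending on $\psi_0$, and $\delta=\delta(k)>0$.
\end{theorem}

Thus along the ray $\xi=y=0$ we have $|\psi|\simeq(T-t)^{-3-b}$, whereas the rate dictated by scaling is $(T-t)^{-1/(2k)}$.

To see the mechanism, consider formally a solution independent of $y$, with $V=0$. It splits into two waves travelling in opposite directions,
\[
 \partial_\xi u=-f(S)w,\qquad \partial_\eta w=f(S)u,\qquad S=\omega(u,w),
\]
where $\omega$ is a real symplectic form on $\C^2$. If $w$ is large only in a very thin layer near $\xi=0$, then $u$ crosses the layer almost unchanged, $u\approx U(\eta)=\sum U_j\eta^j$. The second equation is then an ODE, which can blow up. In general the layer is too thick, and the reaction on $u$ cannot be neglected. Suppose however that the three numbers $\omega(U_0,U_j)$, $j=1,2,3$, vanish. Then the ODE reduces to \eqref{eq:TF} for $s=S/\eta$. Its singular solution has an instability of exponent $\mu\sim\sqrt{2k}$, so that the layer has thickness $\eta^\mu$, and for large $k$ the reaction is negligible.

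In three dimensions this scenario requires six conditions. Three are the conditions on $U$, and three more suppress the instability and its two transverse derivatives. But a spacetime point and a null direction through it depend on exactly six parameters. For all nearby data we shall find a point and a direction where the six conditions hold.

\begin{remark}
The assumption $k>100$ is used only through the inequality
\begin{equation}\label{eq:mu}
 \mu>13+2b .
\end{equation}
Indeed $kb=4+b$, so that $ka(a+1)=2k+(4+b)(3+b)$, and \eqref{eq:mu} is equivalent to $k>99+40b+4b^2$. This holds for $k\ge101$. We have not optimized the threshold. The cubic equation $k=1$ is \emph{not} covered: there the ODE is linear, and we do not know whether stable blow up occurs. Notice also that, as in \cite{DZ}, we do not exclude earlier singularities outside the cone.
\end{remark}

\begin{remark}
Amplification along a null ray, in boosted frames, is also at the basis of \cite{DZ}, where the ray equation is linear. Trading unstable modes for Poincar\'e symmetries is familiar from the stability of ODE blow up for wave equations \cite{MZ}, \cite{DS}. Our topological argument is a discrete version of the one in \cite{CMM}. For a Schr\"odinger equation, stable blow up with a large power was obtained in \cite{OAI} by a different, self-similar construction. To our knowledge, the mechanism described above is new, and no open set of blow up data was known for \eqref{eq:main}, for any $f$.
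\end{remark}

\section{Estimates for the free flow}

All choices of Dirac matrices are unitarily equivalent. With $\sigma_1,\sigma_2$ the Pauli matrices, we take
\[
 \alpha_j=\begin{pmatrix}0&-i\sigma_j\\ i\sigma_j&0\end{pmatrix}\ (j=1,2),\qquad
 \alpha_3=\begin{pmatrix}-I&0\\0&I\end{pmatrix},\qquad
 \beta=\begin{pmatrix}0&I\\I&0\end{pmatrix}.
\]
We write the spinor as $(u,iw)$ with $u,w\in\C^2$, and from now on $\psi$ denotes the pair $(u,w)$. Let $D=\sigma_1\partial_{y_1}+\sigma_2\partial_{y_2}$, so that $D^2=\Delta_y$ and $\Box=\partial_t^2-\Delta=\partial_\xi\partial_\eta-D^2$. Equation \eqref{eq:main} becomes
\begin{equation}\label{eq:null}
 L\psi=f(S)J\psi+B\psi,
\end{equation}
where $B$ is skew-hermitian (it is unitarily equivalent to $iV$) and
\[
 L\psi=(\partial_\xi u-Dw,\ \partial_\eta w-Du),\qquad J\psi=(-w,u),
\]
\[
 S=\overline\psi\psi=\omega(u,w):=-2\operatorname{Im}(u^*w).
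\]
Besides translations, we use the \emph{boosts} and the \emph{null rotations} $\psi\mapsto M\psi\circ\Lambda$, given respectively by
\begin{align}
 \Lambda(\xi,\eta,y)&=(\xi/\nu,\nu\eta,y),& M\psi&=(\nu^{1/2}u,\nu^{-1/2}w),\label{eq:boost}\\
 \Lambda(\xi,\eta,y)&=(\xi+\theta\cdot y+|\theta|^2\eta,\ \eta,\ y+2\eta\theta),&
 M\psi&=(u+(\theta\cdot\sigma)w,\ w),\label{eq:rot}
\end{align}
with $\nu>0$ and $\theta\in\R^2$. A direct computation gives
\[
 L(M\psi\circ\Lambda)=(M^*)^{-1}(L\psi)\circ\Lambda,\qquad M^*JM=J .
\]
Since $\psi^*J\psi=iS$, these maps preserve \eqref{eq:null}, with $B$ replaced by the skew-hermitian matrix $(M^*)^{-1}(B\circ\Lambda)M^{-1}$.

The cone $\mathcal C=\{t<0,\ |x|\le-t\}$, on which $\xi,\eta\ge0$ and $|y|^2\le4\xi\eta$, is invariant under the anisotropic dilations
\[
 G_\tau(\xi,\eta,y)=(\tau^\mu\xi,\ \tau\eta,\ \tau^{\frac{\mu+1}2}y).
\]
Let $\Sigma=\mathcal C\cap\{t=-1\}$, a unit ball. The spacelike discs
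\[
 \Sigma_\tau=G_\tau\Sigma=\mathcal C\cap\{\eta/\tau+\xi/\tau^\mu=1\}
\]
foliate $\mathcal C$ and move to the future as $\tau\downarrow0$. On $\Sigma_\tau$ we have $\rho\simeq\tau$. The corresponding symmetry of the equation $L\psi=0$ is
\[
 \Gamma_\tau(u,w)=(u\circ G_\tau,\ \tau^{\frac{\mu-1}2}w\circ G_\tau).
\]
Notice that $(U(\eta),0)$ is a free solution for every function $U$. In the rescaled variables, all free solutions are close to one of this type:

\begin{lemma}\label{lem:free}
Let $N\ge\mu/2+6$ be an integer, and let $L\psi=0$ in the part of $\mathcal C$ above $\Sigma$. There is a $\C^2$-valued polynomial $P(\eta)$ of degree at most $3$, depending linearly and boundedly on $\psi|_\Sigma\in H^N$, such that
\[
 \|\Gamma_q(\psi-(P,0))\|_{H^N(\Sigma)}\le C_0q^4\|\psi\|_{H^N(\Sigma)},\qquad 0<q\le1 .
\]
\end{lemma}

\begin{proof}
Assume $\|\psi\|_{H^N(\Sigma)}=1$. Extending the data to $\R^3$, we see that $\psi$ is bounded in $C^{N-2}$ up to the vertex. Let $P$ be the Taylor polynomial of $u(0,\eta,0)$ at $\eta=0$. If $\partial^\alpha$ is a monomial in $\partial_\xi,\partial_\eta,\partial_y$, then $\partial^\alpha\Gamma_q=q^{[\alpha]}\Gamma_q\partial^\alpha$ with $[\alpha]\ge|\alpha|$. Since $(\mu-1)/2\ge4$, Taylor's formula shows that the derivatives of order at most $N-2$ of $\Gamma_q(\psi-(P,0))$ are $O(q^4)$ on $\Sigma$.

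The flux of the charge of $\psi$ through $\Sigma_q$ is $q^{\mu+2}$ times the flux of $\Gamma_q\psi$ through $\Sigma$, and it does not exceed the flux of $\psi$ through $\Sigma$. Applying this to $\partial^\alpha\psi$ with $N-1\le|\alpha|\le N$ we get
\[
 \|\partial^\alpha\Gamma_q\psi\|_{L^2(\Sigma)}\lesssim q^{|\alpha|-1-\mu/2}\le q^4,
\]
while $\partial^\alpha P=0$.
\end{proof}

\section{The reduced wave equation}

The component $w$ will be approximated by a solution $W=(W_0,W_1,W_2,W_3)$, with values in $\R^4$, of the system
\begin{equation}\label{eq:red}
 \Box W=\partial_\xi\big(Z(W)^k\,\mathbf c\big),
\end{equation}
where
\[
 Z(W)=W_0+\eta W_1+\eta^2W_2,\qquad \mathbf c=(0,-\eta^2,\eta,1).
\]
Since $kb=4+b$, this system is invariant under
\[
 (\cG_\tau W)_j=\tau^{j+b}\,W_j\circ G_\tau,\qquad j=0,1,2,3 .
\]
We first construct an invariant solution. The argument is the classical one for the Thomas--Fermi equation (compare \cite{Som}).

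\begin{lemma}\label{lem:profile}
Problem \eqref{eq:TF} has a solution $s$, smooth in a neighbourhood of $\{\xi,\eta\ge0\}\setminus\{0\}$, which satisfies on this set $s>0$ and $s_\xi<0$. Moreover $s(0,\eta)=c_*\eta^{-a}$, where $c_*^{k-1}=a(a+1)$.
\end{lemma}

\begin{proof}
The function $\Theta(\eta)=c_*\eta^{-a}Y(-\log\eta)$ solves $\Theta''=\eta^{k+1}\Theta^k$ if and only if $Y=Y(x)$ solves
\[
 Y''+(2a+1)Y'=a(a+1)(Y^k-Y).
\]
By \eqref{eq:exps}, the equilibrium $Y=1$ is a saddle with unstable exponent $\mu$. One branch of its unstable manifold is $Y(x)=H(e^{\mu x})$, with $H(z)=1-z+\dots$ analytic near $z=0$.

For large $\eta$ we have $\Theta>0$ and $\Theta'<0$. By convexity this persists as $\eta$ decreases, so that $Y>0$. As long as $0<Y<1$, the function $e^{(2a+1)x}Y'$ decreases, so that $Y'<0$. Hence $Y$ exists on $\R$ and decreases to an equilibrium, which must be $0$. The exponents at $0$ are $-a$ and $-a-1$, thus $Y=O(e^{-x})$ as $x\to+\infty$. This gives $\Theta=O(\eta^{-b})$ and $\Theta''=O(\eta^{k-3-b})$ as $\eta\downarrow0$. Therefore $\Theta$ and $\Theta'$ have limits at $0$, with $\Theta(0)>0$, and $\Theta$ extends smoothly across $0$ as a solution. We set
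\[
 s(\xi,\eta)=c_*\eta^{-a}H(\xi\eta^{-\mu})=\xi^{-a/\mu}\Theta(\eta\xi^{-1/\mu}).
\]
The first formula gives the claims for $\eta>0$, since $H'<0$ on $[0,\infty)$. The second gives them near $\eta=0$.
\end{proof}

We now define
\[
 \Phi=\Big(0,\ \ s-\eta s_\eta,\ \ s_\eta,\ \ -\int_\eta^\infty\big(\eta's(\xi,\eta')\big)^kd\eta'\Big),
 \qquad \Phi^F(\xi,\eta)=\Phi(F\xi,\eta).
\]
The integrand is $O(\eta'^{-4-b})$, and $\Phi$ is smooth in a neighbourhood of $\mathcal C$. We have
\begin{equation}\label{eq:Phi}
 Z(\Phi)=\eta s,\qquad \partial_\eta\Phi=Z(\Phi)^k\mathbf c,\qquad \cG_\tau\Phi=\Phi,\qquad \Phi_3<0 \ \text{ on }\mathcal C.
\end{equation}
Thus $\Phi^F$ solves \eqref{eq:red} for all $F>0$. The linearization at $\Phi$ is
\begin{equation}\label{eq:lin}
 \Box\phi=\partial_\xi(A\phi),\qquad A\phi=k(\eta s)^{k-1}Z(\phi)\,\mathbf c .
\end{equation}
Let $\cH^N=H^N(\Sigma)\times H^{N-1}(\Sigma)$. We identify a solution with its Cauchy data on $\Sigma$. For $0<\tau\le1$, let $\cT_\tau$ be the operator which maps the data of a solution $\phi$ of \eqref{eq:lin} to the data of $\cG_\tau\phi$. Then $\cT_\tau\cT_{\tau'}=\cT_{\tau\tau'}$. The four solutions
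\[
 \phi^0=\xi\partial_\xi\Phi,\qquad \phi^1=\partial_\xi\Phi,\qquad
 \phi^2=y_1\partial_\xi\Phi,\qquad \phi^3=y_2\partial_\xi\Phi
\]
are eigenvectors of $\cT_\tau$, with eigenvalues $1$, $\tau^{-\mu}$, $\tau^{\frac{1-\mu}2}$, $\tau^{\frac{1-\mu}2}$. Everything else decays:

\begin{proposition}\label{pro:lin}
For $N$ large enough there are bounded functionals $\pi_0,\dots,\pi_3$ on $\cH^N$, dual to $\phi^0,\dots,\phi^3$, and constants $C_0,\delta_0>0$ with the following property. For $q=2^{-n}$, the projection $\Pi r=r-\sum(\pi_ir)\phi^i$ commutes with $\cT_q$, and
\[
 \|\cT_q\Pi r\|_{\cH^N}\le C_0q^{\delta_0}\|\Pi r\|_{\cH^N}.
\]
\end{proposition}

\begin{proof}
We complexify the spaces and write $\cT=\cT_{1/2}$.

\emph{Step 1: the essential spectrum.} The energy inequality bounds $\cT_\tau$ on each $\cH^N$, locally uniformly in $\tau$. By the semigroup property there is $M_0$ such that
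\begin{equation}\label{eq:growth}
 \|\cT_\tau\|_{\cH^1\to\cH^1}\lesssim\tau^{-M_0},\qquad 0<\tau\le1 .
\end{equation}
If $|\alpha|=N-1$, then $\partial^\alpha\phi$ solves \eqref{eq:lin} with the source $\partial_\xi[\partial^\alpha,A]\phi$, which contains at most $N-1$ derivatives of $\phi$. Also, $\partial^\alpha\cG_\tau=\tau^{[\alpha]}\cG_\tau\partial^\alpha$ with $[\alpha]\ge N-1$. Thus \eqref{eq:growth} and Duhamel's formula give
\[
 \|\cT_\tau\phi\|_{\cH^N}\le C_N\tau^{N-1-M_0}\|\phi\|_{\cH^N}+C_{N,\tau}\|\phi\|_{\cH^{N-1}} .
\]
We recall Hennion's theorem \cite{Hen}. Suppose that $\cT$ is bounded on a Banach space $X$, compactly embedded in a normed space $X'$, and that $\|\cT^n\phi\|_X\le C\gamma^n\|\phi\|_X+C_n\|\phi\|_{X'}$ for all $n$. Then the essential spectral radius of $\cT$ is at most $\gamma$.

For $N\ge M_0+2$ we can take $\gamma=1/2$. Hence the spectrum of $\cT$ outside the open unit disc consists of finitely many eigenvalues, with a spectral subspace $\mathcal E$ of finite dimension. The rest of the spectrum lies in a smaller disc. Since $\phi^0,\dots,\phi^3\in\mathcal E$, it is enough to prove that they span $\mathcal E$.

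\emph{Step 2: the elements of $\mathcal E$.} For $N'>N$, the spectral projection on $\cH^{N'}$ is the restriction of the one on $\cH^N$, because the resolvents agree on a circle of radius slightly less than $1$. Since $\cH^{N'}$ is dense and $\dim\mathcal E<\infty$, we get $\mathcal E\subset\cH^{N'}$ for all $N'$. On $\mathcal E$ the operator $\cT$ is invertible, and $\cT^{-n}$ grows at most polynomially in $n$. Thus every element of $\mathcal E$ is the datum of a smooth solution $\phi$ of \eqref{eq:lin} on the whole of $\mathcal C$, and for all $\alpha$
\begin{equation}\label{eq:ancient}
 \sup_\Sigma|\partial^\alpha\cG_\tau\phi|\le C_\alpha\tau^{b/2},\qquad \tau\ge1 .
\end{equation}
The derivatives of $\phi$ of order $d$ in $y$ also solve \eqref{eq:lin}, and satisfy \eqref{eq:ancient} with the exponent
\[
 \gamma_d=b/2-d(\mu+1)/2
\]
in place of $b/2$. If $\gamma_d<-M_0$ they vanish, as we see by applying \eqref{eq:growth} from $\Sigma_\tau$ and letting $\tau\to\infty$. Hence $\phi$ is a polynomial in $y$.

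\emph{Step 3: the leading coefficient.} Let $d$ be the degree of this polynomial, and let $\chi(\xi,\eta)$ be a derivative of $\phi$ of order $d$ in $y$. By \eqref{eq:lin}, the function $\partial_\eta\chi-A\chi$ does not depend on $\xi$. By \eqref{eq:ancient} it tends to zero as $\xi\to\infty$, so that
\[
 \partial_\eta\chi=A\chi .
\]
Moreover $\chi\to0$ as $\eta\to\infty$, again by \eqref{eq:ancient}. In particular $\chi_0=0$. The function $p=\chi_1+\eta\chi_2$ satisfies
\[
 p_\eta=\chi_2,\qquad p_{\eta\eta}=k\eta^{k+1}s^{k-1}p,\qquad p\to0\ \text{ as }\eta\to\infty .
\]
The function $s_\xi$ solves the same ODE, tends to zero, and never vanishes. A real solution which vanishes at $\eta=1$ and at infinity is zero, since its square is convex. Therefore $p=c(\xi)s_\xi$, where $c=p(\xi,1)/s_\xi(\xi,1)$ is smooth on $[0,\infty)$. Integrating the equation for $\chi_3$ from infinity, we obtain $\chi=c(\xi)\partial_\xi\Phi$.

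Now $\cG_\tau\chi=\tau^{-\mu}c(\tau^\mu\xi)\partial_\xi\Phi$, and $\partial_\xi\Phi$ does not vanish. Thus for fixed $\xi$ and all large $\tau$,
\[
 |c^{(j)}(\xi)|\lesssim\tau^{(1-j)\mu+\gamma_d},\qquad j=0,1,2 .
\]
If $d\ge2$ this gives $c=0$, hence $d\le1$. If $d=1$ it gives $c'=0$, and after subtracting a combination of $\phi^2,\phi^3$ we are reduced to $d=0$. If $d=0$ it gives $c''=0$, so that $\phi$ is a combination of $\phi^0,\phi^1$.
\end{proof}

Since $\partial_F\Phi^F=\phi^0$ at $F=1$, all data $W$ close to $\Phi$ in $\cH^N$ have a unique decomposition
\begin{equation}\label{eq:mod}
 W=\Phi^F+r,\qquad \pi_0r=0,
\end{equation}
with $F$ close to $1$. The pair $(F,r)$ is a Lipschitz function of $W$.

\section{The Dirac equation with potential}

We now show that the rescaled Dirac equation is a small perturbation of the two flows just studied. Fix $N$ for which Lemma \ref{lem:free} and Proposition \ref{pro:lin} hold, with a common constant $C_0$. Using \eqref{eq:mu}, fix $\delta>0$ and then $q=2^{-n_0}\le1/2$ such that
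\begin{equation}\label{eq:delta}
 \delta<\delta_0,\qquad 2\delta\le b,\qquad 4\delta\le\frac{\mu-13}2-b,
\end{equation}
\begin{equation}\label{eq:q}
 C_0q^{1-3\delta}\le\frac12,\qquad C_0q^{\delta_0-\delta}\le\frac12 .
\end{equation}
We shall work in the truncated cones
\[
 K=\{-1\le t\le-q^\mu/2,\ |x|\le-t\},\qquad
 K^+=\{-1\le t\le-q^\mu/2,\ |x|\le d_0-t\},
\]
where $d_0>0$ is so small that the $\Phi^F$, $1/2\le F\le2$, are smooth near $K^+$. Note that $K\supset\Sigma_q$. The norm $\|\phi\|_K$ is the supremum of the $L^2$ norms of all spacetime derivatives of order at most $N$, over the sections of $K$ by hyperplanes of slope at most $1-q^\mu$. These include $\Sigma_q$. The same notation is used for $K^+$.

The last parameter is a small number $\tau_0$. We always have $0<\tau\le\tau_0$, and \emph{implicit constants are independent of $\tau_0$ and $\tau$}.

\subsection*{The potential}
In this section $\psi$ is obtained by the boost \eqref{eq:boost}, with $\nu=\tau_0^{(\mu-1)/2}$, from a solution of \eqref{eq:null} whose matrix $B$ obeys fixed bounds together with all its derivatives. Then
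\begin{equation}\label{eq:resc}
 L\Gamma_\tau\psi=(\tilde fJ+B^\tau)\Gamma_\tau\psi,\qquad \tilde f=\tau^{\frac{\mu+1}2}f(S)\circ G_\tau .
\end{equation}
Here, in terms of the $2\times2$ blocks of $B$,
\[
 B^\tau=\begin{pmatrix}\tau^\mu\nu^{-1}B_{11}&\tau^{\frac{\mu+1}2}B_{12}\\
 \tau^{\frac{\mu+1}2}B_{21}&\tau\nu B_{22}\end{pmatrix}
 \quad\text{at the point }\ (\tau^\mu\nu^{-1}\xi,\ \tau\nu\eta,\ \tau^{\frac{\mu+1}2}y).
\]
Let $B_0(\eta)=\nu B_{22}(0,\nu\eta,0)$. Since $\tau^\mu\nu^{-1}\le\tau^{(\mu+1)/2}$, we have on $K^+$, with all derivatives,
\begin{equation}\label{eq:B}
 B^\tau=\operatorname{diag}\big(0,\tau B_0(\tau\eta)\big)+O(\tau^{\frac{\mu+1}2}).
\end{equation}
We remove the first term by means of the unitary matrix $R(\eta)$ which solves $R'=B_0R$, $R(0)=I$. It preserves $\omega$, and on $K^+$, with all derivatives,
\begin{equation}\label{eq:R}
 \tilde R:=R(\tau\eta)=I+O(\tau\nu).
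\end{equation}

\subsection*{The unknowns}
Fix a real basis $e_0,\dots,e_3$ of $\C^2$ such that
\[
 \omega(e_2,e_1)=\omega(e_3,e_0)=1/g,
\]
and $\omega$ vanishes on the four other pairs. Let $U^\circ=e_0+\eta e_1+\eta^2e_2$. To a polynomial $U=\sum_{j=0}^3U_j\eta^j$ close to $U^\circ$ we associate the numbers
\[
 z_j=\omega(U_0,U_j)\quad(j=1,2,3),\qquad \lambda=\big(g\,\omega(U_2,U_1)\big)^{\frac1{k-1}},
\]
and the real linear forms
\[
 \ell_j=\lambda\,\omega(U_j,\cdot)\quad(j=0,1,2),\qquad
 \ell_3=\frac{\lambda^k\,\omega(e_3,\cdot)}{g\,\omega(e_3,U_0)} .
\]
They are close to the forms $\omega(e_j,\cdot)$, and so they are a basis of the dual space. The \emph{unknowns at scale $\tau$ relative to $U$} are
\begin{equation}\label{eq:unk}
 h=\tau^{-3-3\delta}\,\Gamma_\tau\big(\psi-(RU,0)\big),\qquad
 W_j=\tau^{j+b}\,\ell_j\big((R^{-1}w)\circ G_\tau\big).
\end{equation}
Both contain $w$. The pair $h=(h_u,h_w)$ gives a rough bound for the whole spinor, while $W$ gives precise information on $w$. In particular
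\begin{equation}\label{eq:wsize}
 (R^{-1}w)\circ G_\tau=\sum_j\tau^{-j-b}W_j\,\ell_j^*,
\end{equation}
where $\ell_j^*$ is the basis of $\C^2$ dual to $\ell_j$.

\begin{lemma}\label{lem:frame}
Let $U,U'$ be close to $U^\circ$, and assume that for $j=0,1,2$
\[
 U_j'-U_j=\sum_{j<i\le2}O(\tau^{i-j+2\delta})\,U_i+O(\tau^{3-j+2\delta}).
\]
Then the unknowns $W,W'$ at scale $\tau$ relative to $U,U'$ differ by multiplication by a constant matrix $I+O(\tau^{2\delta})$.
\end{lemma}

\begin{proof}
The ratios $\lambda'/\lambda$ and $\ell_3'/\ell_3$ are scalars of the form $1+O(\tau^{2\delta})$. For $j\le2$, insert \eqref{eq:wsize} in the definition of $W_j'$.
\end{proof}

In the following, $Q$ denotes any polynomial in the real components of $(h,W)$, of bounded degree, whose coefficients are smooth functions on $K^+$ with uniformly bounded derivatives of each order.

\begin{lemma}\label{lem:system}
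Assume
\begin{equation}\label{eq:U}
 |U-U^\circ|\le\tau_0^\delta,\qquad |z_j|\le\tau^{3-j+2\delta}\quad(j=1,2,3).
\end{equation}
Then
\begin{align}
 S\circ G_\tau&=\lambda^{-1}\tau^{-b}\big(Z(W)+\tau^{2\delta}Q\big),\label{eq:S}\\
 Lh&=\tau^\delta Q,\label{eq:h}\\
 \Box W&=\partial_\xi\big(Z(W)^k\mathbf c\big)+\tau^{2\delta}\big(\partial_\xi Q+\partial_{y_1}Q+\partial_{y_2}Q\big).\label{eq:W}
\end{align}
\end{lemma}

\begin{proof}
Write $\Gamma_\tau\psi=(\tilde u,\tilde w)$ and $\varepsilon=\tau^{\frac{\mu-7}2-b}$. By \eqref{eq:delta} we have $\varepsilon\le\tau^{3+4\delta}$. The definitions give
\begin{equation}\label{eq:tilde}
 \tilde R^{-1}\tilde u=U(\tau\eta)+\tau^{3+3\delta}Q,\qquad
 W_j=\varepsilon^{-1}\tau^{j-3}\ell_j(\tilde R^{-1}\tilde w),\qquad \tilde w=\varepsilon Q .
\end{equation}
Expand $\omega(U_3,\cdot)=\sum c_j\ell_j$, with bounded $c_j$. Evaluating at $U_0$ we find
\[
 c_3\,\ell_3(U_0)=-z_3+\lambda(c_1z_1+c_2z_2),
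\]
so that $c_3=O(\tau^{2\delta})$. Now we insert \eqref{eq:wsize} and \eqref{eq:tilde} in $S=\omega(R^{-1}u,R^{-1}w)$. The coefficients $U_0,U_1,U_2$ contribute $\lambda^{-1}\tau^{-b}Z(W)$. The coefficient $U_3$ contributes $\eta^3\sum c_j\tau^{3-j-b}W_j=\tau^{2\delta-b}Q$, and the remainder contributes $\tau^{3\delta-b}Q$. This proves \eqref{eq:S}. Since $kb=4+b$ and $b\ge2\delta$, it follows that
\begin{equation}\label{eq:f}
 \tilde f=\varepsilon g\lambda^{-k}\big(Z(W)^k+\tau^{2\delta}Q\big).
\end{equation}
Equation \eqref{eq:h} follows from \eqref{eq:resc}, \eqref{eq:B} and \eqref{eq:f}, because $(RU,0)$ is a free solution and $\tau B_0\tilde w=\tau^{4+3\delta}B_0h_w$.

Next we claim that
\begin{equation}\label{eq:c}
 g\lambda^{-k}\tau^{j-3}\ell_j(\tilde R^{-1}\tilde u)=\mathbf c_j+\tau^{2\delta}Q,\qquad j=0,1,2,3 .
\end{equation}
By \eqref{eq:tilde} we can replace $\tilde R^{-1}\tilde u$ with $U(\tau\eta)$. For $j=3$ the left side is then $1+O(\tau)$. For $j=0,1,2$ it is $1/\omega(U_2,U_1)$ times, respectively,
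\[
 \sum_{i=1}^3z_i\tau^{i-3}\eta^i,\qquad
 -z_1\tau^{-2}+\omega(U_1,U_2)\eta^2+O(\tau),\qquad
 -z_2\tau^{-1}+\omega(U_2,U_1)\eta+O(\tau).
\]
Thus \eqref{eq:c} follows from \eqref{eq:U}.

Finally, by \eqref{eq:resc} and \eqref{eq:B},
\[
 \partial_\xi\tilde u=D\tilde w-\tilde f\tilde w+\tau^{\frac{\mu+1}2}Q,\qquad
 \partial_\eta(\tilde R^{-1}\tilde w)=\tilde R^{-1}\big(D\tilde u+\tilde f\tilde u+\tau^{\frac{\mu+1}2}Q\big).
\]
Since $\varepsilon^{-1}\tau^{-3}\tau^{(\mu+1)/2}=\tau^{1+b}$, the second equation and \eqref{eq:tilde}--\eqref{eq:c} give
\begin{equation}\label{eq:first}
 \partial_\eta W_j=\varepsilon^{-1}\tau^{j-3}\ell_j(\tilde R^{-1}D\tilde u)+Z(W)^k\mathbf c_j+\tau^{2\delta}Q .
\end{equation}
We apply $\partial_\xi$, which commutes with $\tilde R$, and use the first equation. The term $D^2\tilde w$ gives $\Delta_yW_j$. The other two terms give $y$-derivatives of $\varepsilon\tau^{-3}Q$ and of $\tau^{1+b}Q$. Since $\varepsilon\tau^{-3}\le\tau^{4\delta}$, this proves \eqref{eq:W}.
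\end{proof}

\begin{lemma}\label{lem:short}
Assume \eqref{eq:U}, and assume that on the base $t=-1$ of $K$ the Cauchy data satisfy
\[
 \|h\|_{H^N}\le1,\qquad W=\Phi^F+r,\qquad |F-1|\le\tau_0^\delta,\qquad \|r\|_{H^N\times H^{N-1}}\lesssim\tau^\delta .
\]
If $\tau_0$ is small, the solution exists on $K$, and
\[
 \|h-h^{\rm lin}\|_K\lesssim\tau^\delta,\qquad
 \|W-\Phi^F-r^{\rm lin}\|_K\lesssim(\tau_0\tau)^\delta .
\]
Here $h^{\rm lin}$ solves $Lh^{\rm lin}=0$ with the data of $h$, and $r^{\rm lin}$ solves \eqref{eq:lin} with data $r$. The same holds with $K^+$ in place of $K$.
\end{lemma}

\begin{proof}
By finite speed of propagation, the solution can be continued as long as $h$ is bounded in $H^N$ on the time sections of $K$. The difference $\phi=W-\Phi^F$ satisfies
\[
 \Box\phi-\partial_\xi(A\phi)=\partial_\xi\mathcal N+\tau^{2\delta}(\partial_\xi Q+\partial_{y_1}Q+\partial_{y_2}Q),
\]
\[
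 \mathcal N=\big(Z(\Phi^F+\phi)^k-Z(\Phi^F)^k\big)\mathbf c-A\phi .
\]
Let $\|\phi(t)\|$ be the $H^N\times H^{N-1}$ norm of $(\phi,\phi_t)$ on the section at time $t$. Suppose that $\|h(t)\|_{H^N}\le2$ and $\|\phi(t)\|\le1$ up to some time. The space $H^{N-1}$ is an algebra, and $h_t$ is given by \eqref{eq:h}. Hence the right side of \eqref{eq:h} is $O(\tau^\delta)$ in $H^N$, while the right side of the equation for $\phi$ is bounded in $H^{N-1}$ by
\[
 C(\tau_0^\delta+\|\phi(t)\|)\|\phi(t)\|+C\tau^{2\delta}.
\]
The energy inequalities and Gronwall's lemma give $\|h(t)\|_{H^N}\le1+C\tau^\delta$ and $\|\phi(t)\|\lesssim\tau^\delta$. By continuity these bounds hold on all of $K$.

The two source terms are therefore $O(\tau^\delta)$ and $O((\tau_0\tau)^\delta)$. The same is true with time derivatives included, as these are computed from the equations. We conclude by applying the energy inequalities to $h-h^{\rm lin}$ and $\phi-r^{\rm lin}$, in the part of $K$ below a spacelike hyperplane.
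\end{proof}

We say that $(\psi,U)$ is \emph{controlled at scale $\tau$} if the data of the unknowns \eqref{eq:unk} on $\Sigma$, decomposed as in \eqref{eq:mod}, satisfy
\begin{equation}\label{eq:control}
 \|h\|_{H^N(\Sigma)}\le1,\qquad \|\Pi r\|_{\cH^N}\le\tau^\delta,\qquad
 |U-U^\circ|+|F-1|\le\tau_0^\delta-\tau^\delta .
\end{equation}
The six unstable quantities are collected in the vector
\[
 \zeta=\big(\tau^{-2-2\delta}z_1,\ \tau^{-1-2\delta}z_2,\ \tau^{-2\delta}z_3,\
 \tau^{-\delta}\pi_1r,\ \tau^{-\delta}\pi_2r,\ \tau^{-\delta}\pi_3r\big).
\]

\begin{proposition}\label{pro:step}
Let $\tau_0$ be small, and let $(\psi,U)$ be controlled at scale $\tau$, with $|\zeta|\le1$. Then $\psi$ exists in $\mathcal C$ between $\Sigma_\tau$ and $\Sigma_{q\tau}$, and there is $U'$ such that $(\psi,U')$ is controlled at scale $q\tau$. Moreover
\begin{equation}\label{eq:step}
 |U'-U|+|F'-F|\lesssim(\tau_0\tau)^\delta,\qquad \zeta'=\mathsf M\zeta+O(\tau_0^\delta),
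\end{equation}
where $\mathsf M$ is a fixed matrix with $\|\mathsf M^{-1}\|<1$. The polynomial $U'$ and the new data depend continuously on $U$, on the data, and on the potential.
\end{proposition}

\begin{proof}
Lemma \ref{lem:short} applies. Let $P$ be the polynomial given by Lemma \ref{lem:free} for $h^{\rm lin}$, and define
\[
 U'(\tau\eta)=U(\tau\eta)+\tau^{3+3\delta}P(\eta).
\]
Then $U_j'-U_j=O(\tau^{3-j+3\delta})$, and therefore $z_j'-z_j=O(\tau^{3-j+3\delta})$. The first new unknown is
\[
 h'=q^{-3-3\delta}\,\Gamma_q\big(h-(\tilde RP,0)\big).
\]
By Lemmas \ref{lem:free} and \ref{lem:short}, together with \eqref{eq:R} and \eqref{eq:q},
\[
 \|h'\|_{H^N(\Sigma)}\le C_0q^{1-3\delta}+C\tau^\delta\le1 .
\]
By Lemmas \ref{lem:frame} and \ref{lem:short}, the data of the second new unknown are
\[
 W'=\Phi^F+\cT_qr+O((\tau_0\tau)^\delta)\quad\text{in }\cH^N .
\]
Since $\pi_0\cT_qr=0$, we obtain
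\[
 F'=F+O((\tau_0\tau)^\delta),\qquad r'=\cT_qr+O((\tau_0\tau)^\delta).
\]
Proposition \ref{pro:lin} and \eqref{eq:q} give $\|\Pi r'\|_{\cH^N}\le(q\tau)^\delta$. The last condition in \eqref{eq:control} persists because $C(\tau_0\tau)^\delta\le\tau^\delta-(q\tau)^\delta$. Finally, \eqref{eq:step} holds with
\[
 \mathsf M=\operatorname{diag}\big(q^{-2-2\delta},\ q^{-1-2\delta},\ q^{-2\delta},\ q^{-\mu-\delta},\
 q^{\frac{1-\mu}2-\delta},\ q^{\frac{1-\mu}2-\delta}\big).
\]
Continuity follows from the continuous dependence of $H^N$ solutions on the data and the coefficients.
\end{proof}

\section{Blow up for the nonlinear Dirac equation}

It remains to choose the data, and to use the Poincar\'e group to suppress $\zeta$. Let $m=N+2$. We translate time so that the data of \eqref{eq:main} are given at $t=-\tau_0^{(\mu+1)/2}$, and we apply the boost \eqref{eq:boost} with $\nu=\tau_0^{(\mu-1)/2}$. The initial hyperplane becomes $\{\eta/\tau_0+\xi/\tau_0^\mu=1\}$, which contains $\Sigma_{\tau_0}$. On it we prescribe
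\begin{equation}\label{eq:ref}
 u=U^\circ(\eta)+(y_1\eta+y_2\eta^3)e_3,\qquad \omega(e_j,w)=\Phi_j(\xi,\eta)\quad(j=0,\dots,3),
\end{equation}
for $|y|\le\tau_0^\delta$ and $-d_0/2\le\eta/\tau_0\le1+d_0/2$. We cut off smoothly in $y/\tau_0^\delta$ and $\eta/\tau_0$ outside this set.

In the original frame this defines $\psi_0^\circ\in C_c^\infty$, supported where $|y|\lesssim\tau_0^\delta$ and $|x_3|\lesssim\tau_0^{(\mu+1)/2}$. Its charge satisfies
\[
 \|\psi_0^\circ\|_{L^2}^2\lesssim\tau_0^{\frac{\mu+1}2}\big(\nu^{-1}+\nu\tau_0^{-6-2b}\big)\lesssim\tau_0 .
\]
Thus the support and the norm are as small as we like.

Let $\tau_1=\tau_0/2$. For $p$ in the closed unit ball $\mathbb B$ of $\R^6$, we set
\[
 y_1^0=-g\tau_1^{2+2\delta}p_1,\qquad \eta^0=-g\tau_1^{1+2\delta}p_2,\qquad y_2^0=-g\tau_1^{2\delta}p_3,
\]
\[
 \xi^0=\tau_1^{\mu+\delta}p_4,\qquad \theta=\tau_1^{\frac{\mu-1}2+\delta}(p_5,p_6).
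\]
Given a solution $\psi$ in the boosted frame, let $\psi^p$ be obtained by applying the null rotation \eqref{eq:rot} to $\psi(\xi+\xi^0,\eta+\eta^0,y+y^0)$. In the original frame this operation is a small translation and a null rotation with parameter $\theta/\nu=O(\tau_0^\delta)$. Hence $\psi^p$ is of the type considered in the previous section, uniformly in $p$. We also set
\[
 \hat U(\eta)=U^\circ(\eta)+(y_1^0\eta+y_2^0\eta^3)e_3,\qquad U^p(\eta)=\hat U(\eta+\eta^0).
\]

\begin{lemma}\label{lem:init}
Let $\tau_0$ be small. There is $\epsilon'>0$ such that, for all $\psi_0$ satisfying \eqref{eq:data} and all $p\in\mathbb B$, the solution $\psi^p$ exists in $\mathcal C$ between the initial hyperplane and $\Sigma_{\tau_1}$. The pair $(\psi^p,U^p)$ is controlled at scale $\tau_1$, its data depend continuously on $p$, and
\begin{equation}\label{eq:init}
 \zeta=p+O(\tau_0^\delta).
\end{equation}
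\end{lemma}

\begin{proof}
Consider first $\psi_0=\psi_0^\circ$. By \eqref{eq:R}, at the scales $\tau_0$ and $\tau_1$, replacing $R$ with $I$ or with the matrix associated to another value of $p$ changes bounded unknowns $h,W$ only by $O(\tau_0)$. We shall do this freely.

Let $h,W$ be the unknowns at scale $\tau_0$ of $\psi(\xi,\eta,y+y^0)$, relative to $\hat U$. This polynomial satisfies \eqref{eq:U}. On the base of $K^+$, formula \eqref{eq:ref} gives, with all tangential derivatives,
\[
 \tilde u-\hat U(\tau_0\eta)=O(\tau_0^{\frac{\mu+1}2}),\qquad
 D\tilde u=O(\tau_0^{\frac{\mu+1}2}),\qquad \tilde w=O(\varepsilon).
\]
Thus $h=O(\tau_0^\delta)$ there. Lemma \ref{lem:frame}, applied to $U^\circ$ and $\hat U$, gives $W=\Phi+O(\tau_0^{2\delta})$. By \eqref{eq:first} and \eqref{eq:Phi}, the transversal derivative $\partial_\eta(W-\Phi)$ is also $O(\tau_0^{2\delta})$. Lemma \ref{lem:short} now shows that the solution exists on $K^+$, and that
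\[
 \|h\|_{K^+}\lesssim\tau_0^\delta,\qquad \|W-\Phi\|_{K^+}\lesssim\tau_0^{2\delta}.
\]

We next apply the translation by $(\xi^0,\eta^0)$ and the null rotation. In the variables rescaled by $G_{\tau_0}$, they form a Poincar\'e transformation within $O(\tau_0^\delta)$ of the identity. It maps $\Sigma_{1/2}$ to a section of slope less than $1-q^\mu$ in the interior of $K^+$. The part of the transformed cone between $t=-1$ and this section is also contained in $K^+$.

The transformation maps the free solution $(\hat U,0)$ to $(U^p,0)$. Hence the unknown $h$ of $(\psi^p,U^p)$ at scale $\tau_1$ is $O(\tau_0^\delta)$ in $H^N(\Sigma)$. As for $W$, the component $w$ is only composed with the change of variables. At scale $\tau_1$ this has the form
\[
 \xi\mapsto\xi+\tau_1^\delta(p_4+p_5y_1+p_6y_2)+O(\tau_0^{2\delta})\eta,\qquad
 \eta\mapsto\eta+O(\tau_0^{2\delta}).
\]
Lemma \ref{lem:frame} applies to $\hat U$ and $U^p$. Therefore the data at scale $\tau_1$ are
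\[
 W=\Phi+\tau_1^\delta(p_4\phi^1+p_5\phi^2+p_6\phi^3)+O(\tau_0^{2\delta})\quad\text{in }\cH^N .
\]
It follows that $F-1$ and $\Pi r$ are $O(\tau_0^{2\delta})$, and so is $U^p-U^\circ$. This proves \eqref{eq:control} with strict inequalities, and also the last three components of \eqref{eq:init}. The first three follow from the explicit values, for $U=U^p$,
\[
 -gz_1=y_1^0+(1+3y_2^0)(\eta^0)^2,\qquad -gz_2=(1+3y_2^0)\eta^0,\qquad -gz_3=y_2^0 .
\]

Now keep $\tau_0$ fixed. So far we have used the smooth solution with data $\psi_0^\circ$ only on a compact family of translates of $G_{\tau_0}K^+$. In the original frame their bases lie in $\{|x|<\epsilon\}$. If $\epsilon'$ is small, the solution with data $\psi_0$ exists on these sets too. It is uniformly close to the previous one in $H^{N+2}$ on each time section, hence in $C^N$. This preserves all the estimates, and gives the continuity in $p$.
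\end{proof}

\begin{proof}[Proof of Theorems \ref{the:open} and \ref{the:profile}]
Fix $\psi_0$ satisfying \eqref{eq:data}, and let $\tau_n=q^{n-1}\tau_1$ for $n\ge1$. For each $p\in\mathbb B$ we start from Lemma \ref{lem:init} and iterate Proposition \ref{pro:step} as long as $|\zeta|<1$. Let $\zeta_n(p)$ be the value of $\zeta$ at scale $\tau_n$. On the relatively open set where $|\zeta_1|,\dots,|\zeta_n|<1$ we have
\[
 \zeta_{n+1}=\mathsf M\zeta_n+E_n,\qquad |E_n|\lesssim\tau_0^\delta,
\]
with $E_n$ continuous in $p$, and a constant independent of $n$.

Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,\infty)$. Put $\chi_n=\prod_{j\le n}\chi(|\zeta_j|)$. The function $\chi_nE_n$, extended by zero, is continuous on $\mathbb B$. Hence so is the map
\[
 p\mapsto p-\zeta_1(p)-\sum_{n\ge1}\chi_n(p)\,\mathsf M^{-n}E_n(p).
\]
By \eqref{eq:init} its values are $O(\tau_0^\delta)$, and by Brouwer's theorem it has a fixed point $p$.

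For this $p$, suppose that $|\zeta_j|\le1/2$ for all $j<n$; this is vacuous if $n=1$. Then $\chi_j=1$ for $j<n$, and
\[
 \zeta_n=\mathsf M^{n-1}\Big(\zeta_1+\sum_{j<n}\mathsf M^{-j}E_j\Big)
 =-\sum_{j\ge n}\chi_j\,\mathsf M^{n-1-j}E_j=O(\tau_0^\delta).
\]
By induction, $|\zeta_n|\le1/2$ for all $n$. Thus $\psi^p$ exists in the whole of $\mathcal C$ above the initial hyperplane, and is controlled at every scale $\tau_n$.

By \eqref{eq:step}, the parameters $F_n,\lambda_n$ converge to positive limits $F,\lambda$, at the rate $O(\tau_n^\delta)$. Between $\Sigma_{\tau_n}$ and $\Sigma_{\tau_{n+1}}$ we have $\rho\simeq\tau_n$. By Lemma \ref{lem:short}, the unknowns at scale $\tau_n$ satisfy there, pointwise,
\[
 h=O(1),\qquad W=\Phi^F+O(\tau_n^\delta).
\]
In particular $u$ is bounded. From \eqref{eq:S}, \eqref{eq:wsize} and \eqref{eq:Phi} we obtain, as $\rho\to0$,
\[
 S=\lambda^{-1}\eta\,s(F\xi,\eta)+O(\rho^{\delta-b}),\qquad |w|\simeq\rho^{-3-b}.
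\]
By the homogeneity of $s$, a further boost reduces $F$ to $1$. This proves \eqref{eq:asym}.

In the original frame the vertex is a point $(T,X)$ with $T\simeq\tau_0^{(\mu+1)/2}$, so that $T<\epsilon$ for small $\tau_0$. If the $H^m$ solution of \eqref{eq:main} existed on $[0,T]$, it would be bounded. By finite speed of propagation it would coincide in the cone with the unbounded solution just constructed. Hence its lifespan is at most $T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dense}]
Let $\varphi\in C_c^\infty$, and let $\chi\in C_c^\infty$ be equal to $1$ on the unit ball. By Theorem \ref{the:open}, the function $(1-\chi(x/\epsilon))\varphi+\psi_0^\circ$ is an interior point, in $H^m$, of the set of data which blow up. It converges to $\varphi$ in $L^2$ as $\epsilon\to0$.
\end{proof}

\end{document}
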